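\documentclass[11pt,reqno]{amsart}
\usepackage[colorlinks]{hyperref}
\usepackage{amssymb}

\title{Twisted Fourier--Mukai partners \linebreak and derived embeddings of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand \O {\mathcal O}
\newcommand \C {\mathbb C}
\newcommand \Z {\mathbb Z}
\newcommand \V {\mathcal V}

\DeclareMathOperator \Br {Br}
\DeclareMathOperator \Hom {Hom}
\DeclareMathOperator \End {End}
\DeclareMathOperator \Ext {Ext}
\DeclareMathOperator \ext {ext}
\DeclareMathOperator \Pic {Pic}
\DeclareMathOperator \Supp {Supp}
\DeclareMathOperator \SL {SL}
\DeclareMathOperator \tr {tr}
\DeclareMathOperator \ch {ch}
\DeclareMathOperator \coker {coker}

\newtheorem* {thmA} {Theorem A}
\newtheorem* {thmB} {Theorem B}
\newtheorem* {thmC} {Theorem C}
\newtheorem* {cor*} {Corollary}
\newtheorem {prop} {Proposition} [section]
\theoremstyle{definition}
\newtheorem {rmk} [prop] {Remark}

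\begin{document}

\begin{abstract}
Bridgeland, Maciocia, and Kawamata determined when two complex surfaces have equivalent derived categories.  We replace equivalences with fully faithful functors, and allow Brauer classes and positive characteristic.  If $X$ is a minimal surface that is not ruled, then $D^b(X,\alpha)$ embeds in the twisted derived category of another surface if and only if that surface is a blow-up of a twisted Fourier--Mukai partner of $(X,\alpha)$.  We also classify the twisted partners of all surfaces.  Enriques surfaces in characteristic 2 are excluded throughout.  The proofs rest on a Higgs field attached to any embedding and on a sharp form of Mukai's lemma.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{twisted surface} $(X,\alpha)$ is a smooth projective surface over an algebraically closed field $k$, together with a class $\alpha \in \Br(X)$.  Two twisted surfaces are \emph{partners} if their derived categories of twisted sheaves are equivalent.  Over $\C$ and without twists, the partners of every surface were found by Bridgeland and Maciocia \cite{bm} and Kawamata \cite{kawamata}.  Their classification has since been carried over to twisted sheaves and to positive characteristic one class of surfaces at a time.  For example, Addington and Wray \cite{aw} showed that a twisted complex Enriques surface is its own only partner.

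Behind this lies a broader question.  A blow-up gives a fully faithful functor between derived categories, and one hopes that, equivalences aside, there is no other reason for one surface to sit inside another.  We prove this for surfaces that are not ruled, and we complete the list of partners.  \emph{In all three theorems, $X$ is assumed not to be an Enriques surface in characteristic 2.}

\begin{thmA}
Let $(X,\alpha)$ and $(Y,\beta)$ be twisted surfaces, with $X$ minimal and not ruled.  There is a fully faithful functor $D^b(X,\alpha) \to D^b(Y,\beta)$ if and only if there are a partner $(M,\gamma)$ of $(X,\alpha)$ and a birational morphism $g\colon Y \to M$ with $\beta = g^*\gamma$.
\end{thmA}

To describe the partners, let $X \to C$ be a relatively minimal genus one fibration, possibly quasi-elliptic and possibly with multiple fibers.  Let $K = k(C)$, and let $J$ be the Jacobian of the generic fiber.  Then $X$ gives a class $\xi \in H^1(K,J)$, and $\alpha$ gives a class $a \in H^1(K,J)$, well-defined modulo $\xi$; see \S\ref{fibrations}.  Call two twisted fibrations over $C$ \emph{related} if some isomorphism of their Jacobians puts their pairs $(a,\xi)$ in the same $\SL_2(\Z)$-orbit.

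\begin{thmB}
Related fibrations are partners.  Conversely, if $(X,\alpha)$ and $(Y,\beta)$ are partners and are not isomorphic, then one of the following holds:
\begin{enumerate}
\item $X$ and $Y$ are both K3 or both abelian, $Y$ is a moduli space of stable $\alpha$-twisted sheaves on $X$, and $\beta$ is the twist of the universal sheaf.
\item $K_X \not\equiv 0$, and $(X,\alpha)$ and $(Y,\beta)$ admit related fibrations.
\item $X$ and $Y$ are both bielliptic, and the Albanese fibration of $(X,\alpha)$ is related to a twisted bielliptic surface $(X',\alpha')$, one of whose fibrations is related to $(Y,\beta)$.
\end{enumerate}
\end{thmB}

\begin{thmC}
In characteristic zero, a twisted surface $(X,\alpha)$ has finitely many partners.  The same holds in positive characteristic if $X$ is neither K3 nor abelian.
\end{thmC}

\begin{cor*}
If $X$ is an Enriques surface in characteristic $\ne 2$ or a minimal surface of general type, and $D^b(X,\alpha)$ embeds in $D^b(Y,\beta)$, then $Y$ is a blow-up of $X$ and $\beta$ is the pullback of $\alpha$.  Moreover, no $D^b(X,\alpha)$ as in Theorem A embeds in the derived category of a rational surface.
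\end{cor*}

\noindent The last statement is invisible to topological K-theory: a Barlow surface has the same K-groups and Euler form as a del Pezzo surface of degree 1.

The closest precursor of Theorem A is due to Li, Lin, and Zhao \cite{llz}.  They prove it without twists when $K_X$ is ample and $h^0(K_X) \ne 0$, where their result holds in any dimension, and when $X$ is a K3 surface of Picard rank one.  For K3 and abelian surfaces, much of Theorem B is known from work of Huybrechts and Stellari \cite{hs}, Yoshioka \cite{yoshioka}, Lieblich and Olsson \cite{lo}, Bragg \cite{bragg}, and Li and Zou \cite{lz}; our proof of (1) uses no Torelli theorem and no lifting.  Other cases were treated by Martinez Navas \cite{mn}, and untwisted bielliptic surfaces in any characteristic by Tochitani \cite{tochitani}.  The equivalences between related fibrations generalize those of Bridgeland \cite{bridgeland_ell}, C\u{a}ld\u{a}raru \cite{andrei}, and Donagi and Pantev \cite{dp}; for the generic fibers, compare Antieau, Krashen, and Ward \cite{akw} and Srivastava, Tirabassi, and Vivares \cite{stv}.  We use, and do not reprove, the fact that a twisted Enriques surface has no partner but itself, which is \cite{aw} in characteristic zero and Honigs, Lieblich, and Tirabassi's \cite[Thm.~1.1]{hlt} in odd characteristic.

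In \S\ref{points} we show that a two-dimensional family of objects that behave like points can be traded, birationally, for a family of stable sheaves.  In \S\ref{moduli} and \S\ref{fibrations} we complete such families to partners, and in \S\ref{partners} we deduce Theorems B and C.  In \S\ref{embeddings} we show that an embedding produces such a family, which gives Theorem A.  Apart from Enriques surfaces in characteristic 2, we leave two questions open: the analogue of Theorem A for ruled $X$, and the cases missing from Theorem C.

\subsection*{Conventions}
Functors are exact and $k$-linear.  ``Ruled'' means birationally ruled, and ``bielliptic'' includes quasi-bielliptic; we refer to \cite{badescu,bombieri} for the classification of surfaces.  From Grothendieck \cite{brauer} we use that the Brauer group of a smooth surface injects into that of any dense open set, and is a birational invariant among projective surfaces.  We also use that it vanishes for a proper curve over a separably closed field, and for a regular surface that is proper and flat over the henselization of a smooth curve at a closed point.

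By \cite[Thm.~1.1]{cs}, a fully faithful functor between twisted derived categories is induced by a unique kernel $P$.  For an equivalence, the left and right adjoints agree, so $P \otimes \omega_X \cong P \otimes \omega_Y$.  Restricting a cohomology sheaf of $P$ to a normalized curve, we find that
\begin{equation} \label{support}
K_X \cdot \Gamma = K_Y \cdot \Gamma \quad \text{for every curve } \Gamma \subset \Supp P.
\end{equation}
Since $\Supp P$ surjects onto both factors, nefness and numerical triviality of the canonical class are shared by partners.  So are the order of the canonical bundle and the number $c_2 = \chi(\O_\Delta,\O_\Delta)$; cf.\ \cite[Chs.~4--6]{huybrechts}.

\section{Families of points} \label{points}

Fix a twisted surface $(X,\alpha)$, and abbreviate $E \otimes \omega_X$ as $E\omega$.  Let $U$ be a smooth connected quasi-projective surface, let $\beta \in \Br(U)$, and let $E \in D^b(U \times X, \beta^{-1} \boxtimes \alpha)$.  For a closed point $u \in U$, the functor with kernel $E$ gives a homomorphism of algebras
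\[ \textstyle \bigwedge^* T_u U = \Ext^*(\O_u,\O_u) \to \Ext^*(E_u,E_u). \]
The image $\kappa_v$ of a tangent vector $v$ is its Kodaira--Spencer class.  It is natural in $E$, and $\kappa_v \circ \kappa_v = 0$.  We call $E$ a \emph{family of points} if
\begin{enumerate}
\item[(P1)] $E_u\omega \cong E_u$ for all $u$,
\item[(P2)] $\kappa\colon T_u U \to \Ext^1(E_u,E_u)$ is an isomorphism for all $u$, and
\item[(P3)] $E_u \not\cong E_{u'}$ for $u \ne u'$.
\end{enumerate}
The kernel of an equivalence is an example.  As with \eqref{support}, condition (P1) implies that $K_X$ has degree zero on every curve in $\Supp E_u$.

Our plan is to break $E$ into pieces and to keep only the piece that moves.  We freely replace $U$ with a dense open subset.

\subsection{Discarding the rigid part}

Mukai's lemma \cite[\S2]{mukai} bounds $\Ext^1$ of the two ends of a triangle in terms of $\Ext^1$ of the middle; for its use on K3 surfaces in this spirit, see \cite{hms,hartmann}.  For a family of points the bound is sharp, and this lets us recover the middle from the ends, by the open orbit argument familiar from rigid objects.

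\begin{prop} \label{two_step}
Let $E$ satisfy \textup{(P1)} and \textup{(P2)}.  Let $A \to E \to B$ be an exact triangle on $U \times X$ such that $A$ and $B$ satisfy \textup{(P1)} and $\Ext^{\le 0}(A_u,B_u) = 0$ for all $u$.  After shrinking $U$, one of $A$ and $B$ satisfies \textup{(P2)}, while the fibers of the other have $\Ext^1 = 0$ and are all isomorphic.  If $E$ satisfies \textup{(P3)}, then so does the one that satisfies \textup{(P2)}.
\end{prop}

\begin{proof}
Fix $u$ and drop it from the notation, and let $e \in \Ext^1(B,A)$ be the extension class.  By Serre duality, $\Ext^{\ge 2}(B,A) = 0$.  So the spectral sequence of the triangle gives a filtration of $\Ext^1(E,E)$ with three graded pieces.  From bottom to top, they are
\[ Q := \coker\bigl(\End A \oplus \End B \xrightarrow{(f,g) \mapsto fe - eg} \Ext^1(B,A)\bigr), \]
then $\Ext^1(A,A) \oplus \Ext^1(B,B)$, and then the image of the natural map
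\[ \rho\colon \Ext^1(E,E) \to \Ext^1(A,B). \]

Every element of $\Ext^1(E,E)$ is a Kodaira--Spencer class, and these commute with $A \to E$, so $\rho = 0$.  An isomorphism $E \to E\omega$ induces a compatible map $B \to B\omega$, because $\Hom(A,B\omega) = 0$.  Thus $\Ext^1(E,E\omega) \to \Ext^1(A,B\omega)$ vanishes as well.  Its Serre dual is the map $\Ext^1(B,A) \to \Ext^1(E,E)$, whose image is $Q$.  So $Q = 0$, and the Kodaira--Spencer maps give
\[ T_u U \cong \Ext^1(A,A) \oplus \Ext^1(B,B). \]

Neither summand is one-dimensional.  Indeed, since $A \cong A\omega$, Serre duality makes the Yoneda product on $\Ext^1(A,A)$ non-degenerate, whereas $\kappa_v \circ \kappa_v = 0$; and likewise for $B$.  So one summand is all of $T_u U$ and the other is zero.  A fiber with $\Ext^1 = 0$ is isomorphic to all nearby fibers: by cohomology and base change, its identity map extends over an \'etale neighborhood.

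Finally, $Q = 0$ says that the orbit map of $\operatorname{Aut} A \times \operatorname{Aut} B$ at $e$ has surjective differential.  Thus the orbit of $e$ is dense and open in the vector space $\Ext^1(B,A)$.  There is at most one such orbit, so $E_u$ is determined by $A_u$ and $B_u$.  This gives the statement about (P3).
\end{proof}

\subsection{A trace}

Write $\tr\colon \Ext^2(E_u,E_u\omega) \to k$ for the trace of Serre duality.  A map $\theta\colon E \to E\omega$ gives a 2-form $(v,w) \mapsto \tr(\theta \kappa_v \kappa_w)$ on $U$.  Much as in Mumford's theorem on zero-cycles, this form cannot come from a curve.

\begin{prop} \label{trace}
Let $E$ be any object on $U \times X$, and let $\theta\colon E \to E\omega$.  Suppose there is a dense open $V \subset X$ such that $\theta$ acts nilpotently on the cohomology sheaves of $E|_{U \times V}$.  Then $\tr(\theta \kappa_v \kappa_w) = 0$ for general $u$ and all $v,w \in T_u U$.
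\end{prop}

\begin{proof}
The trace is additive along the canonical filtration of $E$ by truncations.  If $E$ is a sheaf, it is also additive along any filtration by $\theta$-stable subsheaves.\footnote{In both cases $\theta$ and the $\kappa_v$ lift to the filtered derived category, so additivity is \cite[Ch.~V, \S3.7]{illusie}.  We shrink $U$ to make all the subquotients flat over it.}  So we may assume that $E$ is a sheaf.

Filter $E$ by the kernels of the powers of $\theta$.  On each graded piece $\theta$ is zero, except for the last quotient, which is supported on $U \times (X \setminus V)$.  Filter this quotient by multiplying by the ideals of the components of $X \setminus V$.  We reduce to a sheaf on $U \times \Gamma$, where $\Gamma$ is a point or an integral curve.

If $\Gamma$ is a curve, remove the largest subsheaf supported over its singular points, and then multiply by the conductor.  This leaves pieces supported over points, which we filter as before, and a piece that is pushed forward from the normalization of $\Gamma$.  So in the end each piece is a family of twisted sheaves pushed forward from a fixed point or a fixed smooth curve.  There $\Ext^2$ vanishes, so $\kappa_v \kappa_w = 0$.
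\end{proof}

\subsection{Reduction to stable sheaves}

Fix an ample line bundle $H$ and a non-zero $\alpha$-twisted vector bundle $\V$ on $X$.  Stability will mean Gieseker stability for the Hilbert polynomial $\chi(\V^\vee \otimes F \otimes H^n)$.

\begin{prop} \label{reduction}
Let $E$ be a family of points.  After shrinking $U$, there is a family of points $F$ over the same $(U,\beta)$ whose fibers are stable sheaves, with $\chi(F_u,F_u) = 0$ and $\Supp F_u \subset \Supp E_u$.  One of the following holds:
\begin{enumerate}
\item[(0)] the $F_u$ are skyscrapers, giving an open immersion $U \to X$ with $\alpha|_U = \beta$;
\item[(1)] there is a genus one fibration $X \to C$, and the $F_u$ are supported on single fibers, which vary with $u$; or
\item[(2)] the $F_u$ have positive rank, and $K_X \equiv 0$.
\end{enumerate}
If $D^b(X,\alpha)$ has no non-zero object with $\Ext^1 = 0$, then $F$ is a shift of $E$.
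\end{prop}

\begin{proof}
We repeatedly choose a canonical triangle for the fiber over $k(U)$, spread it out, and use Proposition \ref{two_step} to replace the family with the end that moves.  Since only objects with $\Ext^1 = 0$ are discarded, the last sentence will be clear.

Using truncations we reduce to a family of sheaves $F$, and using the torsion filtration we make them pure.  If they are 1-dimensional, let $A$ be the largest subsheaf supported on those components of the support that do not depend on $u$.  Then $A$ is not the end that moves.  For otherwise an isomorphism $\theta\colon A \to A\omega$ would give a non-degenerate form $\tr(\theta\kappa_v\kappa_w)$, by Serre duality and (P2), contradicting Proposition \ref{trace}.  So in this case we may assume that every component of the support moves.

Because $K_X$ is numerically trivial on the support, tensoring with $\omega$ preserves the Hilbert polynomial of every subquotient of $F_u$.  So we can use the Harder--Narasimhan filtration to make $F_u$ semistable.

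Next take $A$ to be the largest subsheaf with the same reduced Hilbert polynomial all of whose stable factors $S$ have $\chi(S,S) > 0$, or else the largest one all of whose stable factors have $\chi(S,S) \le 0$.  These are constructed on the geometric generic fiber.  They satisfy $\Hom(A,F/A) = 0$, so they are reduced isolated points of the Quot scheme, and being canonical they descend to $k(U)$.  Repeating this, we reach one of two cases.  In discussing them we write $F$ for a general fiber, so $\ext^1(F,F) = 2$.  By an \emph{orbit} we mean an orbit of stable sheaves under $- \otimes \omega$.
\medskip

\noindent \emph{Case 1: $\chi(S,S) \le 0$ for all stable factors $S$.}  For stable factors in different orbits, $\Hom$ and $\Ext^2$ vanish, so $\chi(S,S') \le 0$.  For stable factors in the same orbit, $\chi(S,S') = \chi(S,S) \le 0$.  Thus
\[ 0 \ge \chi(F,F) = 2\dim\End F - 2. \]
So $F$ is simple, and all the $\chi(S,S')$ vanish.  Then there are no extensions between different orbits, so only one orbit occurs.  Hence for some $j$, a stable quotient of $F$ is isomorphic to a subsheaf of $F\omega^j \cong F$.  Since $F$ is simple, it must be stable.
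\medskip

\noindent \emph{Case 2: $\chi(S,S) > 0$ for all stable factors $S$.}  We show that this cannot happen.  Pass to an \'etale cover of $U$, which preserves (P1) and (P2), and continue with the largest subsheaves whose factors lie in a given orbit.  We may then assume that only one orbit occurs.

If $S\omega \not\cong S$, then for each $j$ at most one of $\Hom(S,S\omega^j)$ and $\Ext^2(S,S\omega^j)$ is non-zero, while $\chi(S,S\omega^j) > 0$.  So every $\Ext^1(S,S\omega^j)$ vanishes, and $\Ext^1(F,F) = 0$, which is false.

If $S\omega \cong S$ then $\ext^1(S,S) \le 1$, and for the same reason it must equal 1.  A generator has non-zero square by Serre duality, so the corresponding self-extension $T$ of $S$ has $\Ext^1(T,S) = \Ext^1(S,T) = 0$.  Therefore $F \cong S^i \oplus T^j$, and $\ext^1(F,F) = i^2 \ne 2$.
\medskip

So $F_u$ is stable and $\chi(F_u,F_u) = 0$.  If it has dimension 0 then $U \to X$ is \'etale and injective, and we are in case (0).  If it has dimension 2 we are in case (2).  If it has dimension 1, then the components of its support move, and hence are nef.  The support is connected and $c_1(F_u)^2 = -\chi(F_u,F_u) = 0$, so it is a single curve $\Gamma_u$ with $\Gamma_u^2 = 0$.  These curves are pairwise disjoint or equal, so they are the general fibers of a fibration.  It has genus one because $K_X \cdot \Gamma_u = 0$.
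\end{proof}

\section{Moduli spaces} \label{moduli}

Twisted sheaves are modules over the algebra $\mathcal End(\V)$.  So semistable ones have projective moduli spaces in any characteristic, both on $X$ and relative to a fibration, by \cite[Thm.~1.1]{langer}; see also \cite{lieblich,yoshioka}.  The stable locus carries a twisted universal sheaf.  A family of stable sheaves satisfying (P2) and (P3) gives an open immersion of $U$ into the moduli space, under which the twist of the universal sheaf restricts to $\beta$.

By the \emph{class} of $F$ we mean $\ch(\V^\vee \otimes F)$ modulo numerical equivalence.  The Euler form is bilinear in the classes, and proportionality of classes does not depend on $\V$.  Given finitely many classes, we can follow Matsuki and Wentworth \cite{mw} and perturb $\V$ so that, in those classes, stable sheaves stay stable and every stable factor of a semistable sheaf $F$ has class proportional to that of $F$.  We then say that $\V$ is \emph{generic}.\footnote{Replace $\V$ with $\V^{\oplus N} \oplus (\V \otimes L^{-1})$.  For a subsheaf $S \subset F$ of the same slope, this changes the difference of the reduced Hilbert polynomials by $\frac1{N+1} L \cdot (c_1(S)/r(S) - c_1(F)/r(F))$, where $r$ is the rank.  For 1-dimensional sheaves, take any subsheaf and let $r = c_1 \cdot H$.  By boundedness, only finitely many vectors occur in the parentheses.  Choose $L$ orthogonal to none of the non-zero ones, and then take $N \gg 0$.}

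The next proposition is the argument of Mukai \cite{mukai} and Bridgeland \cite{bridgeland_ell}, in a form that suits our needs.

\begin{prop} \label{complete}
Suppose that $K_X \equiv 0$ and $X^\circ = X$, or that $X \to C$ is a relatively minimal genus one fibration and $X^\circ$ is the preimage of a dense open $C^\circ \subset C$.  Let $M$ be an irreducible component of the moduli space of semistable sheaves on $X$, or on the fibers over $C^\circ$, respectively.  Suppose that $\dim M \ge 2$, that all sheaves $F$ in $M$ are stable with $\chi(F,F) = 0$, that their supports cover $X^\circ$, and that the general one satisfies $F\omega \cong F$.

Then $M$ is a smooth surface, and the universal sheaf gives an equivalence $\Phi\colon D^b(M,\gamma) \to D^b(X^\circ,\alpha)$.  Every stable sheaf supported in $X^\circ$ whose class is proportional to that of $F$ belongs to $M$.
\end{prop}

\begin{proof}
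By semicontinuity and stability, $F\omega \cong F$ for every $F$ in $M$.  So $\ext^1_X(F,F) = 2$, and $M$ is a smooth surface whose Kodaira--Spencer map is bijective.  By Serre duality, $\bigwedge^* T_F M \to \Ext^*(F,F)$ is then an isomorphism.

If $S \not\cong F$ is a stable sheaf with proportional class, then $\Hom(F,S)$, $\Ext^2(F,S)$, and $\chi(F,S)$ vanish, so $\Ext^*(F,S) = 0$.  Thus $\Phi$ is fully faithful on skyscrapers, and hence is fully faithful.

For $x \in X^\circ$, let $G \to \O_x \to G'$ be the triangle with $G$ in the image of $\Phi$ and $G'$ in its right orthogonal.  The orthogonal is preserved by $\omega$, so Serre duality gives $\Ext^1(G',G) = 0$, and the triangle splits.  Since $x$ lies in the support of some $F$ we have $G \ne 0$, so $G' = 0$.  Thus the orthogonal is zero and $\Phi$ is an equivalence.  The last statement follows, since a sheaf $S$ outside $M$ would lie in the orthogonal.
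\end{proof}

\subsection{K3 and abelian surfaces}

Here stable sheaves $S$ of positive rank are unobstructed.  Indeed, $\Ext^2(S,S) \to H^2(\O_X)$ is an isomorphism, it takes obstructions to the obstructions for $\det S$, and $\Pic X$ is smooth; cf.\ \cite[\S4.5]{hl} and \cite{lieblich,yoshioka}.

\begin{prop} \label{k3}
Let $X$ be K3 or abelian, and let $F$ be a stable sheaf of positive rank with $\chi(F,F) = 0$.  For generic $\V$, the stable sheaves with class proportional to that of $F$ are the points of a partner $(M,\gamma)$ of $(X,\alpha)$.
\end{prop}

\begin{proof}
Take $\V$ generic for the finitely many classes that are proportional to that of $F$ and have at most the same rank.  Let $S$ be a stable sheaf of least rank in any of these classes.  Then there are no strictly semistable sheaves in the class of $S$.  Its moduli space is smooth of dimension 2, so Proposition \ref{complete} applies.
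\end{proof}

\subsection{Enriques surfaces}

On an Enriques surface, a family of points need not extend to a partner.  For example, the line bundles of degree zero on the fibers of an elliptic fibration are parametrized by a rational surface.  We show that ruledness is the only obstruction.

\begin{prop} \label{enriques}
Let $X$ be an Enriques surface in characteristic $\ne 2$, and let $F$ be a family of points whose fibers are stable sheaves of positive rank.  If $U$ is not ruled, then $(U,\beta)$ is open in a partner of $(X,\alpha)$.
\end{prop}

\begin{proof}
Let $\pi\colon \tilde X \to X$ be the K3 cover and $\tau$ its involution.  A stable sheaf with $S\omega \cong S$ is the pushforward of a stable sheaf $\tilde S$, which is unique up to $\tau^*$, and $\pi^* S = \tilde S \oplus \tau^* \tilde S$.

Choose a generic $\V$ and a stable sheaf $S$ of least rank as in the previous proof.  The moduli space for the class of $S$ consists of stable sheaves, and its dimension is at least $\ext^1 - \ext^2 = 1$.

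Suppose first that all these sheaves are $\omega$-invariant.  Then the corresponding sheaves $\tilde S$ are not all rigid.  Since $\ext^1(\tilde S,\tilde S)$ is even, one of them moves in a family of dimension at least 2.  Pushing this family forward gives a component to which Proposition \ref{complete} applies.  It contains every $F_u$, and we are done.

Otherwise we may choose $S$ with $S\omega \not\cong S$, and we will show that $U$ is ruled.  We have $\ext^1(S,S) = \ext^1(S,S\omega) = 1$.  The sheaf $\pi^* S$ is simple and polystable, hence stable.

The sheaves $\tilde F_u$ and $\tau^* \tilde F_u$ form a family over an \'etale double cover $\tilde U \to U$.  The summand $\Ext^1(\tilde F_u,\tilde F_u)$ of $\Ext^1(F_u,F_u)$ contains all the Kodaira--Spencer classes, so it is everything.  Thus $\chi(\tilde F_u,\tilde F_u) = 0$, and since $\chi(F_u,F_u) = 0$ we also have $\chi(\tau^* \tilde F_u,\tilde F_u) = 0$.  The difference of the classes of $\tilde F_u$ and $\tau^* \tilde F_u$ is therefore a divisor class of square zero.  It is orthogonal to $\pi^* H$, so it vanishes by the Hodge index theorem.  Hence the classes of $\tilde F_u$, $\tau^* \tilde F_u$, and $\pi^* S$ are all proportional.

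Perturb $\pi^* \V$, keeping these sheaves stable.  By Proposition \ref{k3}, they all lie in one partner $\tilde M$ of $(\tilde X,\pi^*\alpha)$, which contains $\tilde U$ as an open set.  Pullback by $\tau$ acts on the open set of sheaves that were stable before the perturbation.  This action extends to $\tilde M$, because $\omega_{\tilde M}$ is trivial, and $U$ is birational to $\tilde M/\tau$.  The point $\pi^* S$ is fixed, and the tangent space there is
\[ \Ext^1(S,S) \oplus \Ext^1(S,S\omega), \]
on which $\tau$ acts with eigenvalues $1$ and $-1$.  So $\tau$ negates the 2-form and fixes a non-empty smooth curve.  Then $\tilde M/\tau$ is smooth, $-2K$ is numerically equivalent to the branch curve, and $\tilde M/\tau$ is ruled.
\end{proof}

\section{Genus one fibrations} \label{fibrations}

Let $X \to C$ be a relatively minimal genus one fibration.  Let $K = k(C)$, let $K^s$ be its separable closure, and let $J = \Pic^0(X_K)$.  The curve $X_K$ is regular and geometrically integral, so $J$ is a smooth group of dimension 1.  We first define the pair $(a,\xi)$, then construct relative moduli spaces, and then compare the two.

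\subsection{The invariant}

The class $\alpha$ becomes trivial on $X_{K^s}$, so rank and determinant identify $K_0(X_{K^s},\alpha)$ with $\Z \oplus \Pic(X_{K^s})$.  We get an exact sequence of Galois modules
\[ 0 \to J(K^s) \to K_0(X_{K^s},\alpha) \to N \to 0, \]
in which $J(K^s)$ is the radical of the Euler form.  Here $N \cong \Z^2$ records rank and degree, and $\chi((r,d),(r',d')) = rd' - dr'$.  The degree depends on the trivialization of $\alpha$, but the rank and the class $p = (0,1)$ of a point do not.  The Galois action on $N$ is unipotent with finite image, hence trivial.  So we have a boundary map
\[ \delta\colon N \to H^1(K,J). \]
Choose $\ell \in N$ of rank 1, and put $a = \delta(\ell)$ and $\xi = \delta(p)$.  Two twisted fibrations are related exactly when an isomorphism of Jacobians and an isometry of the lattices $N$ intertwine the maps $\delta$.

The triple $(J,a,\xi)$ determines $(X,\alpha)$.  Indeed, $\xi$ is the class of $\Pic^1(X_K)$, which is the smooth locus of $X_K$.  This determines the regular curve $X_K$, and hence its relatively minimal model.  Next, $a$ is the class of a torsor of twisted line bundles.  Up to a universal sign, it represents $\alpha$ under the Hochschild--Serre map
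\[ \Br(X_K) \to H^1(K,\Pic(X_{K^s})) = H^1(K,J)/\xi, \]
which is injective because $\Br(K) = 0$.

For $c \in C$, let $m_c$ be the multiplicity of the fiber.  Let $L$ be the fraction field of the henselization of $C$ at $c$, and let $\delta_c\colon N \to H^1(L,J)$ be the restriction of $\delta$.  We can trivialize $\alpha$ over the henselization, which gives \emph{local coordinates} $(r,d)$ on $N$.  Since $\Br(L) = 0$, the kernel of $\delta_c$ consists of the classes $(r,d)$ for which $d$ is the degree of a line bundle on $X_L$, that is, for which $m_c \mid d$.  So $\delta_c(N)$ is cyclic of order $m_c$, generated by $\delta_c(p)$.

Call $w \in N$ \emph{admissible} if it is primitive and $\delta_c(w)$ generates $\delta_c(N)$ for every $c$.  In local coordinates this says that $\gcd(d, rm_c) = 1$.

\subsection{Relative moduli spaces}

\begin{prop} \label{relative}
If $w$ is admissible, there are a relatively minimal genus one fibration $M \to C$, a class $\gamma \in \Br(M)$, and a twisted sheaf on $M \times_C X$ that gives an equivalence $D^b(M,\gamma) \to D^b(X,\alpha)$.  It takes skyscrapers to stable sheaves of class $\pm w$.
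\end{prop}

\begin{proof}
If $w = \pm p$, take $M = X$.  Otherwise we may assume that $w$ has rank $r > 0$.  On an integral fiber, $w$ prescribes a coprime rank and degree.  The moduli space of semistable sheaves with these invariants has dimension at least 1: this is due to Atiyah \cite{atiyah} if the fiber is smooth, and follows in general by degenerating a plane cubic.  So the relative moduli space has a component $M$ of dimension at least 2 that dominates $C$.  Take $\V$ generic.

We claim that every sheaf $F$ in $M$ is stable.  Suppose that $F$ lies on the fiber over $c$, whose cycle we write as $m_c D$.  Trivialize $\alpha$ near that fiber, so that $\chi(F) = d$ in local coordinates.  A stable factor $S$ has class $\lambda$ times that of $F$, with $0 < \lambda \le 1$.  By Zariski's lemma, its support cycle is $jD$ for an integer $j$, and $\lambda = j/(rm_c)$.  The difference between $\chi(\V^\vee \otimes S)$ and $\operatorname{rk}\V \cdot \chi(S)$ is linear in the support cycle, so $\chi(S) = \lambda d$.  Thus $rm_c$ divides $jd$.  By admissibility it divides $j$, so $\lambda = 1$.

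Since $\omega$ is trivial on a general fiber, Proposition \ref{complete} applies.  The equivalence is linear over $C$, so it identifies the endomorphisms of the identity functors over each open subset of $C$.  Hence $\O_M$ pushes forward to $\O_C$.  By \eqref{support}, $K_M$ has degree zero on every component of every fiber, so $M \to C$ is a relatively minimal genus one fibration.
\end{proof}

We write $M(w)$ for the twisted surface $(M,\gamma)$.  The same proof works over a dense open $C^\circ \subset C$, provided that $w$ is primitive and the local condition holds at the points of $C^\circ$.

\begin{prop} \label{related}
For relatively minimal twisted genus one fibrations $(X,\alpha)$ and $(Y,\beta)$ over $C$, the following are equivalent:
\begin{enumerate}
\item[(a)] $(Y,\beta) \cong M(w)$ over $C$ for some admissible $w$.
\item[(b)] Over some dense open $C^\circ \subset C$, their derived categories are equivalent via a kernel on the fiber product.
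\item[(c)] They are related.
\end{enumerate}
\end{prop}

\begin{proof}
Proposition \ref{relative} shows that (a) implies (b).

Assume (b).  Base change gives an equivalence $\Phi$ over $K^s$, and hence a Galois-equivariant isometry $K_0(Y_{K^s},\beta) \to K_0(X_{K^s},\alpha)$.  On the radicals, after trivializing the twists, it is
\[ \mathcal L \mapsto \det\Phi(\mathcal L) \otimes \det\Phi(\O)^{-1}. \]
This formula makes sense in families, as does the one for $\Phi^{-1}$, so it is an isomorphism of Jacobians.  Naturality of the boundary map gives (c).

Assume (c).  Identify the Jacobians, and let $g\colon N_Y \to N_X$ be an isometry with $\delta_X g = \delta_Y$.  Since $p$ is admissible for $Y$, the class $w = g(p)$ is admissible for $X$.  By what we have just proved, $M = M(w)$ comes with an identification of Jacobians and an isometry $g'\colon N_M \to N_X$ with $\delta_X g' = \delta_M$.  Composing the equivalence with a shift if necessary, we have $g'(p) = w$.  Now $g'^{-1}g$ takes $p$ to $p$, and hence preserves the rank $\chi(-,p)$.  So $(Y,\beta)$ and $M(w)$ have the same triple $(J,a,\xi)$, which gives (a).
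\end{proof}

\begin{prop} \label{fiberwise}
Let $F$ be a family of points as in case \textup{(1)} of Proposition \ref{reduction}, with $X \to C$ relatively minimal.  Suppose that $(U,\beta)$ is open in a twisted surface $(Y,\beta)$.  Then $(Y,\beta)$ is birational over $C$ to $M(w)$ for some admissible $w$.
\end{prop}

\begin{proof}
Let $C^\circ$ be the set of points with integral fiber.  Being simple, $F_u$ is supported on its fiber scheme-theoretically, and its class in $N$ is a positive multiple of a primitive class $w_0$.  The construction of Proposition \ref{relative} gives a moduli space $M^\circ \to C^\circ$ for $w_0$.  It contains the general $F_u$, by the last statement of Proposition \ref{complete}.

Let $Y' \to C$ be the relatively minimal completion of $M^\circ$.  It is birational to $Y$, so $\beta$ gives a class in $\Br(Y')$, which restricts to the twist of the universal sheaf on $M^\circ$.  Now $(Y',\beta)$ satisfies condition (b) of Proposition \ref{related}, and hence condition (a).
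\end{proof}

\begin{rmk}
Twisting can change the topology of a surface with $p_g = 0$, in contrast to the Enriques case.  Let $X$ be a complex bielliptic surface with group $\Z/2 \times \Z/2$, and let $\alpha = 0$.  Its Albanese fibration has no section and no multiple fibers, so its pair is $(0,\xi)$ with $\xi \ne 0$, and the class of $\O$ is admissible.  The resulting partner has pair $(\pm\xi,0)$.  It is the Jacobian surface, which is bielliptic with group $\Z/2$, carrying a non-trivial Brauer class.  This is an instance of the duality of \cite{andrei,dp}.
\end{rmk}

\section{Partners} \label{partners}

We now assemble the cases, in a form that will serve for both equivalences and embeddings.  We need two facts about a bielliptic surface $X$.

First, any $X'$ related to one of its fibrations is again bielliptic.  It has $K_{X'} \equiv 0$ and $c_2 = 0$, so it is either bielliptic or abelian.  If it were abelian, then $C$ would be an elliptic curve and $J$ would be a constant elliptic curve $J_0$.  Multiplication by the order of $\xi$ would give a dominant rational map $X \dashrightarrow J_0 \times C$, which is impossible because $b_1(X) = 2$.

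Second, $D^b(X,\alpha)$ has no non-zero object with $\Ext^1 = 0$.  On a surface, the cohomology sheaves $A$ of such an object again have $\Ext^1(A,A) = 0$.  If $A$ has positive rank, then $A \otimes L \cong A$ for general $L \in \Pic^0(X)$, which is absurd on taking determinants.  If $A$ is torsion and non-zero, then $\chi(A,A) = -c_1(A)^2 \le 0$, because $X$ has no negative curves, so $\Ext^1(A,A) \ne 0$.

\begin{prop} \label{birational}
Let $(X,\alpha)$ and $(Y,\beta)$ be twisted surfaces, where $X$ is not an Enriques surface in characteristic 2.  Let $E$ be a family of points on $(X,\alpha)$ over a dense open subset of $(Y,\beta)$.  Suppose that either
\begin{enumerate}
\item[(i)] $E$ is the restriction of the kernel of an equivalence, or
\item[(ii)] $K_X$ is nef, and if $X$ is an Enriques surface then $Y$ is not ruled.
\end{enumerate}
Then $(Y,\beta)$ is birational to a partner $(M,\gamma)$ of $(X,\alpha)$.  Under hypothesis \textup{(i)}, it is isomorphic to $(M,\gamma)$.
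\end{prop}

\begin{proof}
Let $F$ be the family given by Proposition \ref{reduction}.  In case (0), take $(M,\gamma) = (X,\alpha)$.

In case (1), the fibration is relatively minimal.  Under (ii) this is clear.  Under (i), the support of the kernel is closed, so every fiber of $X \to C$ lies in $\Supp E_y$ for some $y \in Y$, and $K_X$ is numerically trivial there.  So Proposition \ref{fiberwise} provides $(M,\gamma) = M(w)$.

In case (2), if $X$ is K3 or abelian we use Proposition \ref{k3}.  If $X$ is an Enriques surface then $Y$ is not ruled under either hypothesis, and we use Proposition \ref{enriques}.

It remains to treat case (2) when $X$ is bielliptic.  The Albanese fibration has no multiple fibers, so every primitive class is admissible.  Take $w$ proportional to the class of $F_u$ on the generic fiber, let $(X',\alpha') = M(w)$, and let $\Psi\colon D^b(X',\alpha') \to D^b(X,\alpha)$ be the equivalence.  Then $\Psi^{-1}F$ is a family of points on $X'$, of rank
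\[ \chi(\Psi^{-1}F_u, \O_{x'}) = \chi(F_u, \Psi\O_{x'}) = 0. \]
By the two facts above and the last sentence of Proposition \ref{reduction}, it is generically a shift of a family of stable sheaves.  These have rank 0, so on $X'$ we are in case (0) or (1).

Now assume (i).  If $K_X$ is nef, then so are $K_Y$ and $K_M$, and the birational map $Y \dashrightarrow M$ is an isomorphism.  If not, we are in case (0) or (1).  Let $\tilde Y$ resolve $Y \dashrightarrow M$, and let $W \subset \tilde Y \times X$ be the closure of the union of the $\{u\} \times \Supp F_u$.  Then $W$ surjects onto $\tilde Y$, and it maps into the supports of the kernels of both equivalences.  By \eqref{support}, the pullbacks of $K_Y$ and $K_M$ to $\tilde Y$ are numerically equivalent.  By the negativity lemma, the two maps from $\tilde Y$ have the same exceptional curves, so $Y \cong M$; cf.\ \cite[\S4]{kawamata}.  The Brauer classes agree because they agree on an open set.
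\end{proof}

\begin{proof}[Proof of Theorem B]
Related fibrations are partners by Propositions \ref{relative} and \ref{related}.  For the converse, apply Proposition \ref{birational} to the kernel of an equivalence, and read off $(M,\gamma)$ from its proof.

If $K_X \not\equiv 0$ then only cases (0) and (1) occur, which gives (2).  If $X$ is bielliptic we get (3), where either step may be trivial.  If $X$ is an Enriques surface, then $(Y,\beta) \cong (X,\alpha)$ by \cite{aw,hlt}.

If $X$ is K3 or abelian, then in every case $M$ is a moduli space of stable sheaves, and $K_Y \equiv 0$.  When $X$ is K3 we have $c_2(Y) = 24$, so $Y$ is K3.  When $X$ is abelian we have $c_2(Y) = 0$, and $Y$ is not bielliptic by (3) with the roles reversed, so $Y$ is abelian.
\end{proof}

\begin{proof}[Proof of Theorem C]
The group $H^1(K,J)$ is torsion, so the $\SL_2(\Z)$-orbit of $(a,\xi)$ is finite.  Thus each twisted fibration is related to only finitely many others.  If $K_X \not\equiv 0$, then $X$ has at most one relatively minimal genus one fibration, since $K_X$ is numerically a multiple of the fiber.  A bielliptic surface has at most two, since its Picard rank is 2.  With Theorem B, this settles all cases except K3 and abelian surfaces.

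For these we are in characteristic zero, and may take $k = \C$.  Twisted K3 surfaces have finitely many partners by \cite[Cor.~4.6]{hs}.  Let $X$ be abelian.  Olsson \cite{olsson} shows that the identity component of the automorphism group of the gerbe of $\alpha$ is a derived invariant.  Here it is an abelian variety, and it contains $\Pic^0(Y)$ for every partner $(Y,\beta)$.  An abelian variety has only finitely many abelian subvarieties up to isomorphism \cite{loz}, so finitely many $Y$ occur.

An equivalence also gives an isometry of twisted transcendental lattices $T(Y,\beta) \cong T(X,\alpha)$; see \cite[\S4]{hs} and \cite{lz}.  The index of $T(Y,\beta)$ in $T(Y)$ is the order of $\beta$, so the square of this order divides the discriminant of $T(X,\alpha)$.  Thus finitely many $\beta$ occur on each $Y$.
\end{proof}

\section{Embeddings} \label{embeddings}

Let $\Phi\colon D^b(X,\alpha) \to D^b(Y,\beta)$ be fully faithful, with $K_X$ nef.  We will show that its image contains the general skyscraper of $Y$, and then apply Proposition \ref{birational} to the preimages.  When $Y$ has a non-zero canonical section, Kawatani and Okawa \cite{ko} use it to show that a general skyscraper lies in one component of any semiorthogonal decomposition.  We have no such section, but the embedding itself supplies a substitute.

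\subsection{The Higgs field}

Let $P$ be the kernel of $\Phi$.  The right and left adjoints $\Phi^R$ and $\Phi^L$ have kernels $P^\vee \otimes \omega_X[2]$ and $P^\vee \otimes \omega_Y[2]$.  Because $\Phi$ is fully faithful, there is a natural map
\[ t\colon \Phi^R \cong \Phi^L \Phi \Phi^R \to \Phi^L. \]
Its image under $\Phi$ is the composition $\Phi\Phi^R \to \mathrm{id} \to \Phi\Phi^L$ of counit and unit.  In particular, $t$ is an isomorphism on objects in the image of $\Phi$.  Units and counits are induced by maps of kernels (see \cite{cw}), so $t$ is too.  Dualizing, we get
\[ \theta\colon P \otimes \omega_X \to P \otimes \omega_Y. \]

\begin{prop} \label{not_nilpotent}
For general $y \in Y$, the map
\[ t\colon \Phi^R \O_y \to \Phi^L \O_y \cong \Phi^R \O_y \otimes \omega_X^{-1} \]
does not act nilpotently on the cohomology sheaves.
\end{prop}

\begin{proof}
Let $x \in X$ and $P_x = \Phi(\O_x)$.  The derived fiber at $x$ of the isomorphism $t\colon \Phi^R P_x \to \Phi^L P_x$ is the map
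\[ \Ext^*(P_x,P_x) \to \Ext^*(P_x, P_x \otimes \omega_Y) \]
given by composition with $\theta_x$.  We have $\Ext^*(P_x,P_x) = \bigwedge^* T_x X$.  So for a basis $v,w$ of $T_x X$, the element $\theta_x \kappa_v \kappa_w$ spans $\Ext^2(P_x, P_x \otimes \omega_Y)$, and its trace is non-zero.

Apply Proposition \ref{trace}, regarding $P$ as a family of objects on $Y$ over an open subset of $X$ on which $\omega_X$ is trivial.  We find that $\theta$ is not nilpotent on the cohomology sheaves of $P$ over the generic point of $Y$.  So over that point, one of them has a non-zero quotient on which $\theta$ is injective, and by generic flatness the same holds over a general closed point $y$.

A map of bounded complexes is nilpotent on cohomology sheaves if and only if it is nilpotent in the derived category, and the latter is preserved by duality.  Since $t$ is dual to $\theta$, the proposition follows.
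\end{proof}

\subsection{Splitting the spectral cover}

\begin{prop} \label{skyscraper}
For general $y \in Y$, the object $G = \Phi^R \O_y$ satisfies $\Phi(G) \cong \O_y$ via the counit, and $t\colon G \to G \otimes \omega_X^{-1}$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\pi\colon T \to X$ be the total space of $\omega_X^{-1}$, and let $\lambda$ be the tautological section of $\pi^* \omega_X^{-1}$.  Let $\tilde G$ be the cone of
\[ \lambda - t\colon \pi^*(G \otimes \omega_X) \to \pi^* G. \]
Then $\pi_* \tilde G \cong G$, with $\lambda$ acting as $t$.  In particular $\Supp \tilde G$ is finite over $X$, and hence projective.

Consider an irreducible component of $\Supp \tilde G$ on which $\lambda$ is not identically zero.  If $\lambda$ vanished anywhere on it, it would contain a curve on which $-K_X$ has positive degree, contradicting nefness.  So $\Supp \tilde G$ is the disjoint union of a closed set contained in the zero section and a closed set that avoids it.  This gives a splitting $G = G_0 \oplus G_1$ compatible with $t$, in which $t$ is nilpotent on $G_0$ and an isomorphism on $G_1$.  By Proposition \ref{not_nilpotent}, $G_1 \ne 0$.

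Now the composition
\[ \Phi G_1 \to \Phi\Phi^R \O_y \to \O_y \to \Phi\Phi^L \O_y \to \Phi(G_1 \otimes \omega_X^{-1}) \]
is an isomorphism.  So $\Phi G_1$ is a non-zero direct summand of $\O_y$, and hence is all of it.  Applying $\Phi^R$ gives $G = G_1$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem A]
If $g\colon Y \to M$ is a birational morphism, then $g^*\colon D^b(M,\gamma) \to D^b(Y,g^*\gamma)$ is fully faithful.  This gives one direction.

Conversely, let $\Phi$ be an embedding, and let $U \subset Y$ be a dense open set on which Proposition \ref{skyscraper} holds.  Then the kernel of $\Phi^R$ restricts to a family of points on $(X,\alpha)$ over $(U,\beta)$.  Indeed, (P1) holds because $t$ is an isomorphism, and (P2) and (P3) hold because $\Phi$ is fully faithful and $\Phi\Phi^R \O_y \cong \O_y$.

Suppose that $X$ is an Enriques surface; we must check that $Y$ is not ruled.  Since $\omega_X^2 \cong \O_X$, we have a map $\theta^2\colon P \to P \otimes \omega_Y^2$.  Over $U$ it is an isomorphism, and the fibers of $P$ there are simple with no negative self-extensions.  So over $U$ it is multiplication by a nowhere vanishing section $s$ of $\omega_U^2$.

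Take a cohomology sheaf of $P$ whose support dominates $Y$, and tensor it with a sufficiently positive twisted vector bundle so as to untwist it.  Push forward to $Y$ and divide by torsion.  We get a non-zero torsion-free coherent sheaf $\mathcal M$ on $Y$ with $s \cdot \mathcal M \subset \mathcal M \otimes \omega_Y^2$.  So $s$ is locally integral over $\O_Y$, and hence is regular.  Thus $H^0(\omega_Y^2) \ne 0$, and $Y$ is not ruled.

By Proposition \ref{birational}, $(Y,\beta)$ is birational to a partner $(M,\gamma)$ of $(X,\alpha)$.  Since $K_M$ is nef, $M$ is the minimal model of $Y$, so the birational map is a morphism $g\colon Y \to M$.  Finally $\beta = g^*\gamma$, because the two classes agree on an open set.
\end{proof}

The corollary follows by combining Theorems A and B, and recalling that a partner of a surface with nef canonical class is not ruled.

\end{document}
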